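\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Herman's conjecture for Diophantine tori and\\
Arnold's diffusion in isochronous systems:\\ the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Herman conjectured that a Diophantine Lagrangian torus of a real analytic
Hamiltonian is always accumulated by a set of KAM tori of positive measure.
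We prove that this is true if and only if the number $n$ of degrees of freedom
is at most three. For $n=3$ the KAM tori have density one, with no
non-degeneracy assumption. For every $n\ge4$ and every frequency we construct
an analytic Hamiltonian for which almost every orbit leaves a fixed
neighbourhood of the torus. Accordingly, Arnold's diffusion is exceptional for
three weakly coupled isochronous oscillators, and can occur for almost every
initial condition for four.
\\[2mm]
Keywords: Arnold's diffusion, isochronous systems, Herman's conjecture,
KAM stability, complex small divisors.

\section{Introduction}

We study real analytic Hamiltonians, defined near
${\cal T}_0=\T^n\times\{0\}$, of the form
\begin{equation}\label{H}
H(\vphi,I)=\om\cdot I+O(|I|^2),\qquad \vphi\in\T^n=\R^n/2\pi\Z^n,\quad I\in\R^n,
\end{equation}
together with real analytic, nearly integrable, isochronous systems
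\begin{equation}\label{Hmu}
{\cal H}_\mu=\om\cdot I+\mu f(\vphi,I,\mu),\qquad \mu\ge0.
\end{equation}
The vector $\om$ is called Diophantine if
\begin{itemize}
\item $(H1)$ there are $\gamma_0,\tau>0$ such that
$|k\cdot\om|\ge\gamma_0|k|^{-\tau}$ for all $k\in\Z^n\setminus\{0\}$.
\end{itemize}
Here $|k|=\sum|k_j|$. A {\it KAM torus} is an analytic invariant Lagrangian
torus on which the flow is analytically conjugate to a Diophantine linear flow.

Arnold's diffusion \cite{Arn} is a variation of the actions whose size does not
tend to zero with $\mu$. For isochronous oscillators coupled to a pendulum,
Berti and Bolle \cite{BB} construct diffusion orbits by shadowing and estimate
the time they need. Such constructions produce special orbits and do not say how
much of the phase space takes part in the exchange of energy. Classical KAM
theory does not say it either, because neither (\ref{H}) nor (\ref{Hmu}) need
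satisfy any twist condition. Assuming $(H1)$, we consider two questions.
\begin{description}
\item{$1)$} Does every neighbourhood of ${\cal T}_0$ contain a set of KAM tori
of (\ref{H}) of positive measure? Does this set have density one?
\item{$2)$} Can diffusion be the typical behaviour of the orbits of (\ref{Hmu})?
\end{description}

Herman \cite{He} formulated the positive measure conjecture for elliptic fixed
points of symplectic maps. Its version for tori is the first part of question
$1)$, see \cite{EFK,FK}; the question of density one is raised in \cite{FK}.
R\"ussmann \cite{Ru} proved the conjecture for $n=2$. Eliasson, Fayad and
Krikorian \cite{EFK} proved that ${\cal T}_0$ is never isolated from other KAM
tori, and that the conjecture holds when the Birkhoff normal form is either
non-degenerate in the sense of R\"ussmann or maximally degenerate. The
intermediate cases, which appear for $n\ge3$, were left open. For those,
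Bounemoura and Farr\'e \cite{BF} showed that most nearby orbits look
quasi-periodic for a doubly exponentially long time. Counterexamples are known if
one drops analyticity ($n\ge4$, \cite{EFK}) or the Diophantine condition
($n\ge3$, \cite{FF}). The preprint \cite{Ga} claims the conjecture for elliptic
equilibria and describes the case of tori as similar; the later papers
\cite{FK,FF,BF} treat the conjecture as open.

We answer both questions in all the remaining dimensions.
\begin{itemize}
\item For $n=3$, the KAM tori of every analytic Hamiltonian (\ref{H}) satisfying
$(H1)$ have density one at ${\cal T}_0$ ({\it thm.~\ref{thm:three}}). For every
system (\ref{Hmu}), the proportion of pairs (initial condition, $\mu$) which
diffuse tends to zero with the range of $\mu$ ({\it cor.~\ref{cor:three}}).
\item For $n\ge4$ and every $\om\ne0$, there is an analytic Hamiltonian
(\ref{H}) such that almost every orbit leaves a fixed neighbourhood of
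${\cal T}_0$ ({\it thm.~\ref{thm:four}}). There is also a system (\ref{Hmu}) in
which almost every orbit diffuses, for almost every small $\mu$
({\it thm.~\ref{thm:diff}}).
\end{itemize}
Thus {\it Herman's conjecture for tori holds if and only if $n\le3$}. We do not
consider the conjecture for equilibria and fixed points.

The threshold has a geometric explanation. Follow a curve of actions issuing from
$I=0$, and regard the frequencies of the corresponding approximate tori as a curve
in projective space. KAM tori can be absent only if pieces of this curve lie in
non-Diophantine hyperplanes. These hyperplanes do not contain $\om$, so they must
change from piece to piece as $I\to0$. The question is whether analytic
continuation forbids such a change.

For $n=3$ the curve is, in the only difficult case, infinitely tangent to a line
through $\om$. The non-real points of that line are all Diophantine. We continue
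the KAM equations through them and show that the curve either lies on the line or
has enough curvature. For $n=4$ the curve can be infinitely tangent to a conic.
The resonances of a conic are dense in the complex parameter plane. By opening
infinitely many of them we build ``walls'' which stop analytic continuation,
although the Hamiltonian is holomorphic across them.

Several ingredients come from earlier work. The counterterm method goes back to
Moser \cite{Mo} and Herman, and we use it as in \cite{EFK}. Quasi-analyticity
with respect to a single complex frequency is studied in \cite{MS,CMS}. Frequency
curves made of resonant pieces appear in the smooth example of \cite{EFK}, and
resonant potentials along a curve of frequencies in \cite{FF}. Our walls are a
nonlinear version of Wolff's series of simple fractions \cite{Wo}. They are turned
into vector fields by the dressing method \cite{ZS}. The exchange of a parameter
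with the energy is the device of \cite{HGDR}.

Section 2 treats three degrees of freedom and section 3 treats four or more; they
are independent. The appendix contains the proofs of two lemmas of standard type.

\section{Three degrees of freedom}

In this section $n=3$ and $\om$ satisfies $(H1)$. We allow parameters: the
Hamiltonian $H(\vphi,I;p)$ is real analytic near
$\T^3\times\{0\}\times\{0\}\subset\T^3\times\R^3\times\R^d$, $d\ge0$, and
$H(\vphi,I;0)=\om\cdot I+O(|I|^2)$.

\subsection{The frequency equation}

Set $\tau_1=\tau+4$ and fix $\gamma>0$ such that
$4\gamma e^{-\sqrt{|k|}}\le\gamma_0|k|^{-\tau_1}$ for all $k\ne0$. Define sets of
{\it complex} frequencies by
$$
D_K=\{\om'\in\C^3:\ |k\cdot\om'|\ge\gamma e^{-\sqrt{|k|}}
\ \hbox{ for } 0<|k|\le K\},\qquad D=\bigcap_K D_K .
$$
For $0<\sigma\le1$ let
$V_\sigma=\{|\im\vphi_j|<\sigma,\ |I_j|<\sigma,\ j=1,2,3\}$, and let $\|P\|$ be
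the supremum norm of a holomorphic function $P$ on $V_\sigma$.

\begin{lemma}\label{lem:kam}
There are $\delta>0$, a vector $\lambda(P,\om')\in\C^3$ and a holomorphic map
$\Phi(P,\om')$ on $V_{\sigma/2}$, defined for $\|P\|<\delta$ and all
$\om'\in\C^3$, with the following properties. They are holomorphic in $P$,
$C^\infty$ in $\om'$, and real for real $(P,\om')$. Each $\om'$-derivative, of
any order $\ge0$, of $\lambda$ and of $\Phi-{\rm id}$ is $O(\|P\|)$. Moreover:
\begin{itemize}
\item[$(i)$] if $\om'\in D$, then $\Phi$ is symplectic and
$((\om'-\lambda)\cdot I+P)\circ\Phi={\rm const}+\om'\cdot I+O(|I|^2)$;
\item[$(ii)$] if $P={\rm const}+b\cdot I+O(|I|^2)$ with $b\in\C^3$, then
$\lambda=b$ and $\Phi={\rm id}$;
\item[$(iii)$] for each $K$ there is $\lambda^K$, with the same regularity and
bounds as $\lambda$ uniformly in $K$ and satisfying $(ii)$, which is holomorphic
in $\om'$ near $D_K$, and such that each $\om'$-derivative of
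$\lambda-\lambda^K$ is $O(e^{-K^{2/3}})$.
\end{itemize}
\end{lemma}

\begin{proof} See the appendix. \end{proof}

Replace $H$ by $\e^{-1}H(\vphi,\e I;\e^2p)$, with $\e$ small. Then
$H-\om\cdot I=O(\e)$ on a fixed complex domain. For $x=(c,p)\in\C^{3+d}$ and
$t\in\C$ near $0$, put
$$
P_{x,t}=(1+t)\big(H(\vphi,c+I;p)-\om\cdot c\big)-\om\cdot I .
$$
We look for tori of $(1+t)H$ with frequency $\om+\Om$, where $\Om$ belongs to the
(complexified) plane $\om^\perp$. By $(i)$, such a torus exists if $\om+\Om\in D$
and $\lambda(P_{x,t},\om+\Om)=\Om$.

By $(ii)$ and Cauchy's estimates, $\lambda(P_{x,t},\om+\Om)=t\om+O(\e)$ in $C^1$,
and the remainder vanishes at $x=0$. Hence the equation $\om\cdot\lambda=0$
determines $t=t(x,\Om)$. What remains is the {\it frequency equation}
\begin{equation}\label{freq}
\Om=\Gamma(x,\Om),\qquad
\Gamma(x,\Om):=\lambda(P_{x,t(x,\Om)},\om+\Om)\in\om^\perp .
\end{equation}
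The map $\Gamma$ is smooth, holomorphic in $x$, $O(\e)$ in $C^1$, and
$\Gamma(0,\cdot)=0$. So (\ref{freq}) has a unique solution $\Om(x)$. It is
$C^\infty$ for complex $x$ near $0$, and real for real $x$.

Using $\lambda^K$ instead of $\lambda$ we get $\Gamma^K$ and $\Om^K$, which are
$O(e^{-K^{2/3}})$-close to $\Gamma$ and $\Om$ in every $C^j$ norm. By the
holomorphic implicit function theorem, $\Om^K$ is holomorphic near each $x$ such
that $\om+\Om^K(x)\in D_K$.

We call a real $x$ {\it good} if $\om+\Om(x)$ belongs to $D$ and is Diophantine.
A good $x=(c,p)$ gives a KAM torus of $H(\cdot\,;p)$.

\subsection{The curvature of the frequency curve}

Fix a real unit vector $u$ and restrict everything to $x=\rho u$, $\rho\in\C$.
We write $\Gamma(\rho,\Om)$ and $\Om(\rho)$. Primes denote derivatives with
respect to $\re\rho$. Constants may depend on $u$. A function is {\it flat} if
all its derivatives vanish at $\rho=0$.

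Each $\Om^K$ is holomorphic near $0$. Therefore the Taylor series of $\Om$ at $0$
is a series in $\rho$ alone, with real coefficients. Let ${\cal V}\subset\om^\perp$
be the span of these coefficients. Given a real basis $e_1,e_2$ of $\om^\perp$,
write $\Om=\Om_1e_1+\Om_2e_2$, and similarly for $\Gamma$, and set
$$
W=\Om_1'\Om_2''-\Om_2'\Om_1'' .
$$
We denote Lebesgue measure by $|\cdot|$. The next lemma is of Pyartli's type
\cite{Py}.

\begin{lemma}\label{lem:sub}
For small $r_0$, all $k\neq0$, $0<\kappa<1$ and $b>0$,
$$
\big|\{\rho\in[0,r_0]:\ |W(\rho)|\ge\kappa,\
|k\cdot(\om+\Om(\rho))|\le b\}\big|\le C\kappa^{-3/2}b^{1/2}.
$$
\end{lemma}

\begin{proof} See the appendix. \end{proof}

In the rest of this subsection we assume $\dim{\cal V}=1$. We choose the basis so
that $\Om_1=\rho^m+O(|\rho|^{m+1})$, with $m\ge1$, and $\Om_2$ is flat. Let
$y(\rho)$ be the solution of $y=\Gamma_1(\rho,ye_1)$, and let
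$$
F(\rho)=-\Gamma_2(\rho,y(\rho)e_1).
$$
Then $\Om-ye_1$ is flat, and $\Om(\rho)=y(\rho)e_1$ whenever $F(\rho)=0$. For
small $r_0$ put
$$
f_k(\rho)=k\cdot(\om+y(\rho)e_1),\qquad
{\cal C}=\{\rho\in[0,2r_0]:\ |f_k(\rho)|\ge\tfrac12\gamma_0|k|^{-\tau_1}\
\ \forall k\ne0\}.
$$
The set ${\cal C}$ is compact and contains $0$. With $h=\frac12\tan\frac\pi{4m}$,
define
$$
S=\{0<|\rho|<r_0,\ 0<\arg\rho<\tfrac\pi{4m}\},\qquad
{\cal O}=\{\rho\in S:\ \dist(\rho,{\cal C})<10h^{-1}\im\rho\}.
$$
The open set ${\cal O}$ contains the sector
$S'=\{\rho\in S:\ |\rho|<10h^{-1}\im\rho\}$.

\begin{lemma}\label{lem:dom}
The set ${\cal C}$ has density one at $0^+$. If $r_0$ is small, there is $c_0>0$
such that, for all $K$,
\begin{equation}\label{inD}
\rho\in{\cal O},\quad|\Om-y(\rho)e_1|\le c_0K^{-\tau_1-1}
\quad\Longrightarrow\quad\om+\Om\in D_K .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the inequality defining ${\cal C}$ fails for $k$ at some
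$\rho\le r$. By $(H1)$, $r^m|k\cdot e_1|\ge c|k|^{-\tau}$. So $|k|$ is at least a
negative power of $r$, up to a constant, and the values of $y$ excluded by $k$
fill an interval of length at most $Cr^m|k|^{-4}$. The sum of these lengths is
$o(r^m)$. Since $y'\sim m\rho^{m-1}$, the first claim follows.

The function $y-\rho^m$ is real on the real axis and its gradient is
$O(|\rho|^m)$. Hence $\im y\ge\frac12|\rho|^{m-1}\im\rho$ on $S$. Let
$\rho\in{\cal O}$ and let $\rho_1$ be a nearest point of ${\cal C}$. Then
$$
|f_k(\rho)-f_k(\rho_1)|\le C|k\cdot e_1|\,|\rho|^{m-1}\im\rho\le C|\im f_k(\rho)| .
$$
Thus $|f_k(\rho)|\ge c|f_k(\rho_1)|\ge c'|k|^{-\tau_1}$, with $c'$ independent of
small $r_0$. This gives $|f_k(\rho)|\ge2\gamma e^{-\sqrt{|k|}}$ for all but
finitely many $k$. For the remaining ones the same holds after reducing $r_0$.
Under the hypothesis of (\ref{inD}), with $c_0$ small, we have
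$|k\cdot(\om+\Om)|\ge|f_k(\rho)|/2$ for $|k|\le K$.
\end{proof}

We shall use the two-constants theorem \cite{Ra}: a holomorphic function bounded
by $1$ in a domain, and by $b<1$ on a part of the boundary, is bounded at an
interior point by $b^{\,\varkappa}$, where $\varkappa$ is the harmonic measure of
that part.

Let $\Delta_r$ be the closed disc of centre $(\frac32+\frac{ih}2)r$ and radius
$hr/8$. It lies in $S'$. Mapping $S'$ onto a half-disc by a power of $\rho$, we
see that there is $A=A(m)$ such that the harmonic measure of $\partial\Delta_r$
in $S'\setminus\Delta_r$, seen from a fixed $\rho_*\in S'$, is at least
$c(\rho_*)r^A$ for small $r$. Put $L=L(r)=r^{-A-1}$.

\begin{lemma}\label{lem:alt}
At least one of the following holds.
\begin{itemize}
\item[$(a)$] $\Om(\rho)=y(\rho)e_1$ for all small $\rho\in{\cal C}$.
\item[$(b)$] The set $E_r=\{\rho\in{\cal C}\cap[r,2r]:\ |W(\rho)|\le e^{-L}\}$
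has measure $o(r)$ as $r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $|E_r|\ge\beta r$ along a sequence $r\to0$, with $\beta>0$. Take
$K=L^2$, so that $e^{-K^{2/3}}=o(e^{-L})$. Let $W^K$ be defined from $\Om^K$ as
$W$ is from $\Om$.

{\bf 1st step: $W^K$ is small on $\Delta_r$.}
Let $Q=\{r/2<\re\rho<3r,\ 0<\im\rho<hr\}\subset S$, and
$$
Q'=\{\rho\in Q:\ \im\rho>\dist(\re\rho,{\cal C})\}\subset{\cal O}.
$$
Thus $Q'$ is $Q$ with a triangle removed above each gap of ${\cal C}$. The gaps
at this scale have total length $o(r)$, so $\Delta_r\subset Q'$. On $Q$ we have
$\Om^K-ye_1=O(r^N)$ for every $N$, while $K$ is a fixed power of $1/r$. By
(\ref{inD}), $\Om^K$ is holomorphic in $Q'$, and so is $W^K$. Moreover $W^K$ is
continuous on the closure of $Q$, $|W^K|\le1$ there, and $|W^K|\le e^{-L/2}$ on
the compact set $E_r$.

Let $v$ be the harmonic measure of $E_r$ in $Q$. Let $g$ be the harmonic measure
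of $(r/4,4r)\setminus{\cal C}$ in the upper half-plane. Each removed triangle lies
in the half-disc built on its gap, so $g\ge1/2$ on it. The subharmonic function
$$
\log|W^K|+\tfrac L2(v-2g)
$$
therefore has non-positive upper limits on all of $\partial Q'$, and is
non-positive in $Q'$. On $\Delta_r$ we have $v\ge c\beta$ and $g=o(1)$. Hence
$|W^K|\le e^{-cL}$ on $\Delta_r$, with $c=c(\beta)>0$.

{\bf 2nd step: the curve is close to a line.}
On $\Delta_r$ we have $|(\Om^K_1)'|\ge cr^{m-1}$, and the derivative of
$(\Om_2^K)'/(\Om_1^K)'$ is $W^K/((\Om^K_1)')^2$. Let $\Om_2=a+b\,\Om_1$ be the
tangent line to the curve $\Om^K$ at the centre of $\Delta_r$. Integrating twice,
and reducing $c$,
\begin{equation}\label{line}
\Om_2^K-a-b\,\Om_1^K=O(e^{-cL})\quad\hbox{on }\Delta_r .
\end{equation}
Since $\Om_2$ is flat, the complex numbers $a,b$ are $O(r^N)$ for every $N$.

{\bf 3rd step: continuation along this line.}
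Write $\ell(Y)=Ye_1+(a+bY)e_2$. For {\it all} $|\rho|<r_0$ define $Y_r(\rho)$ and
$F_r(\rho)$ by
$$
Y_r=\Gamma_1^K(\rho,\ell(Y_r)),\qquad F_r=a+bY_r-\Gamma_2^K(\rho,\ell(Y_r)).
$$
The first equation is a contraction in $Y_r$. Hence $Y_r-y$ and $F_r-F$ are
$O(|a|+|b|+e^{-L})=O(r^N)$ for every $N$, uniformly in $|\rho|<r_0$. By
(\ref{inD}), $F_r$ is holomorphic in the whole of ${\cal O}$, and it is uniformly
bounded. In particular its limit $F$ is holomorphic in ${\cal O}$.

By (\ref{line}), on $\Delta_r$ we have $Y_r=\Om_1^K+O(e^{-cL})$, and therefore
$F_r=O(e^{-cL})$. For fixed $\rho_*\in S'$ the two-constants theorem gives
$$
|F_r(\rho_*)|\le C\exp(-c\,r^AL)=C\exp(-c/r)\longrightarrow0 .
$$
So $F=0$ on $S'$. Each small $\rho>0$ in ${\cal C}$ is the end point of a vertical
segment which lies in ${\cal O}$ and reaches $S'$. By analytic continuation and
continuity, $F(\rho)=0$. This is $(a)$.
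\end{proof}

\subsection{The stability theorem}

\begin{lemma}\label{lem:ray}
For every $u$, the set of $\rho>0$ such that $\rho u$ is good has density one at
$0^+$.
\end{lemma}

\begin{proof}
If ${\cal V}=\{0\}$, then $\Gamma(\rho,0)=O(|\Om(\rho)|)$ is flat and holomorphic,
hence zero. So $\Om\equiv0$ and all small $\rho$ are good. If $\dim{\cal V}=1$ and
case $(a)$ of lemma \ref{lem:alt} holds, all small $\rho\in{\cal C}$ are good.

In the two remaining cases we find, for each small $r$, numbers $\kappa,K_1$ and
a set $J_r\subset[r,2r]$ of measure $r-o(r)$ on which $|W|\ge\kappa$ and
$\om+\Om\in D_{K_1}$.
\begin{itemize}
\item If $\dim{\cal V}=2$, choose the basis so that $\Om_1\sim\rho^m$ and
$\Om_2\sim\rho^{m'}$ with $m'>m$. Then $W\sim mm'(m'-m)\rho^{m+m'-3}$. By $(H1)$
we can take $J_r=[r,2r]$, $\kappa=r^{m+m'}$ and $K_1=cr^{-1/(\tau+1)}$.
\item In case $(b)$ take $J_r=({\cal C}\cap[r,2r])\setminus E_r$,
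$\kappa=e^{-L}$ and $K_1=L^4$. Here $\om+\Om\in D_{K_1}$ because $\Om-ye_1$ is
flat.
\end{itemize}
In both cases, by lemma \ref{lem:sub}, the set of $\rho\in J_r$ with
$\om+\Om(\rho)\notin D$ has measure at most
$$
C\kappa^{-3/2}\sum_{|k|>K_1}e^{-\sqrt{|k|}/2}=o(r).
$$
Finally apply lemma \ref{lem:sub} with $b=\eta|k|^{-8}$, sum over $k$, and let
$\eta\to0$. We find that $\om+\Om(\rho)$ is Diophantine for almost every
$\rho\in J_r$.
\end{proof}

\begin{theorem}\label{thm:three}
Let $n=3$, assume $(H1)$, and let $H(\vphi,I;p)$ be real analytic with
$H(\vphi,I;0)=\om\cdot I+O(|I|^2)$. There is $C>0$ with the following property.
Apart from a set of relative measure tending to $0$ with $r$, every point of
$\T^3\times\{|(I,p)|<r\}$ is such that $(\vphi,I)$ lies on a KAM torus of
$H(\cdot\,;p)$ contained in $\{|I|<Cr\}$.

In particular, for every analytic Hamiltonian (\ref{H}) with three degrees of
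freedom and Diophantine frequency, the KAM tori have density one at ${\cal T}_0$.
\end{theorem}

\begin{proof}
The good points form a Borel set. By lemma \ref{lem:ray}, polar coordinates and
dominated convergence, this set has density one at $x=0$. For real $x=(c,p)$ let
$\Phi_x=\Phi(P_{x,t(x,\Om(x))},\om+\Om(x))$ and
$$
\Xi(\vphi,x)=\big(\Phi_x(\vphi,0)+(0,c),\ p\big).
$$
The map $\Xi$ is $O(\e)$-close to the identity in $C^1$ and fixes
$\T^3\times\{0\}$. So it is a bi-Lipschitz diffeomorphism between neighbourhoods
of this torus. For good $x$ it maps $\T^3\times\{x\}$ onto a KAM torus, at
distance $O(|x|)$ from $\T^3\times\{0\}$. The image of the remaining points has
density zero. The initial linear rescaling does not affect the conclusion.
\end{proof}

\begin{corollary}\label{cor:three}
Let $n=3$, assume $(H1)$, and let $f$ in (\ref{Hmu}) be real analytic near
$\T^3\times U\times\{0\}$, with $U\subset\R^3$ compact. For every $\eta>0$, the
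set of $(\vphi,I,\mu)\in\T^3\times U\times(0,\mu_0)$ whose orbit satisfies
$|I(t)-I(0)|>\eta$ at some time has measure $o(\mu_0)$ as $\mu_0\to0$.
\end{corollary}

\begin{proof}
Apply theorem \ref{thm:three}, with $p=\mu$, at each $I_0$ in a compact
neighbourhood of $U$. The part of our set with $|I-I_0|<\mu_0$ has measure
$o(\mu_0^4)$, and at most $C\mu_0^4$ uniformly in $I_0$. Integrate in $I_0$, using
dominated convergence and Fubini's theorem.
\end{proof}

\section{Four degrees of freedom}

Now $\om\ne0$ is arbitrary. After permuting the coordinates we assume
$\om_1\ne0$. We first work on $\T^4$, with angles $\vphi=(\theta,\alpha)$,
$\theta\in\T^3$. The frequency of $\theta$ will follow the conic
$$
\varpi(s)=(\om_1,\ \om_2+s,\ \om_3+s^2).
$$
Our aim is a vector field, analytic in $s$, for which the frequency of $\alpha$ is
locally constant outside a sequence of very short intervals, but not constant.

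We use $2\times2$ matrices $A(\theta,s)$, holomorphic in $\theta$ for
$|\im\theta_j|<1$, and the linear systems $\dot\theta=\varpi(s)$, $\dot v=Av$. The
substitution $v\mapsto\Psi v$ changes $A$ into
$$
\Psi\bullet A=(\varpi(s)\cdot\partial_\theta\Psi+\Psi A)\Psi^{-1}.
$$
Let $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Write
$g^*(\theta,s)=\overline{g(\bar\theta,\bar s)}$, entry by entry, and
$A^\dagger=\sigma_1A^*\sigma_1$. Then
$(\Psi\bullet A)^\dagger=\Psi^\dagger\bullet A^\dagger$.

Let $B_\zeta$ be an open disc of centre $\zeta$ and radius $\varrho$, and let
$z=(s-\zeta)/\varrho$. For a function $g=\sum_{j\in\Z}g_jz^j$ on
$\partial B_\zeta$ we use the algebra norm
$\|g\|_\zeta=\sum_j\sup_\theta|g_j|$. We denote by $P_\zeta g$ the part of $g$
with $j<0$. Two facts will be used repeatedly:
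\begin{itemize}
\item $P_\zeta g$ extends holomorphically outside $B_\zeta$, with modulus at most
$\|g\|_\zeta$;
\item if $g$ is holomorphic in the doubled disc $2B_\zeta$, then
$\|g\|_\zeta\le2\sup_{2B_\zeta}|g|$.
\end{itemize}

\subsection{Walls}

\begin{lemma}\label{lem:wall}
Let $0<R<1$, $0<w<R/2$ and $0<\eta<1$. There is $\e>0$ such that the following
holds for all real $\nu_\pm$ with $|\nu_\pm-\om_4|\le1$ and
$|\nu_+-\nu_-|\le\e$. There are a countable family of discs $B_\zeta$, symmetric
with respect to $\R$, a function $\nu(s)$ on $\C\setminus\bigcup B_\zeta$, and
invertible matrices $T_\zeta(\theta,s)$, $s\in\partial B_\zeta$, such that:
\begin{itemize}
\item[$(i)$] the discs $2B_\zeta$ are disjoint, do not meet $\R$, lie in the
annulus $\big||s|-R\big|<w$, and accumulate only on two circles of this annulus;
\item[$(ii)$] $\nu$ is continuous, holomorphic in the interior of its domain,
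$\nu^*=\nu$, $|\nu-\nu_+|\le\eta$, and
$$
\nu=\nu_-\ \hbox{ for }|s|\le R-w,\qquad \nu=\nu_+\ \hbox{ for }|s|\ge R+w;
$$
\item[$(iii)$] $T_{\bar\zeta}=T_\zeta^\dagger$,
$\sum\|T_\zeta-1\|_\zeta\le\eta$, and $T_\zeta\bullet(\frac i2\nu\sigma_3)$ is
the boundary value of a matrix holomorphic in $B_\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
Constants depend only on $R,w,\om$. In the proof $\zeta$ denotes centres in the
upper half-plane; the other discs are their conjugates.

{\bf 1st step: the discs.} For $j\ge1$ let
$$
d_j=\frac w{40j^2},\qquad t_1=0,\quad t_{j+1}=t_j+20d_j,\qquad q_j=q_0j^6,
$$
where $q_0$ is a large integer. Note that $t_\infty=\lim t_j<w$. Define
$$
O_j^+=\{|s|\ge R+t_j\},\quad O_j^-=\{|s|\le R-t_j\},\quad
M_j=\{\big||s|-R\big|\le t_j\},
$$
and let $\Lambda_j^\pm$ be the circles $|s|=R\pm(t_j+10d_j)$.

A {\it node of level $j$ and sign $\pm$} is a point $\zeta$ within distance $d_j$
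of $\Lambda_j^\pm$, with $\im\zeta\ge d_j/4$, such that
$\nu_\pm+k\cdot\varpi(\zeta)=0$ for some $k=k_\zeta=(k_1,k_2,q_j)\in\Z^3$. Since
$\zeta$ is not real, this equation is equivalent to
$$
\re\zeta=-\frac{k_2}{2q_j},\qquad
|\zeta|^2=\frac{\nu_\pm+k_1\om_1+k_2\om_2+q_j\om_3}{q_j}.
$$
So the nodes lie on vertical lines with spacing $1/(2q_j)$. On each line,
$(\im\zeta)^2$ runs through an arithmetic progression with step $|\om_1|/q_j$. It
follows that the nodes of level $j$ are $c/q_j$-separated, that there are at most
$Cq_j^2$ of them, and that $|k_\zeta|\le Cq_j$.

Let $\xi\in\Lambda_j^\pm$ with $\im\xi\ge0$. If $q_0$ is large, the rectangle
$|\re(s-\xi)|\le d_j/4$, $d_j/4\le\im(s-\xi)\le d_j/2$ contains at least
$cd_j^3q_j^2\ge q_j$ nodes of level $j$. All of them are within $d_j$ of $\xi$.

Let $B_\zeta$ have radius $\varrho=c_1/q_j$, with $c_1$ small. Then $(i)$ holds.
For $\zeta$ of level $j$ and sign $\pm$ we have
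$2B_\zeta\subset O_j^\pm\cap M_{j+1}$, and
\begin{equation}\label{quad}
\nu_\pm+k_\zeta\cdot\varpi(s)=q_j(s-\zeta)(s-\bar\zeta)=a_\zeta(z+a_\zeta'z^2),
\qquad |a_\zeta|\ge cd_j,\quad|a_\zeta'|\le\tfrac1{100}.
\end{equation}

Put $\e_1=\e$, $\e_{j+1}=e^{-q_j}\e_j$, and $L_j=\exp(C_0q_j\log(j+1))$. We take
$C_0$ so large that $L_j$ exceeds $100\cdot8^{q_j}$, the number of nodes of level
$j$, and the numbers $e^{|k_\zeta|}$ and $1/|a_\zeta|$ for these nodes. It will
also absorb the factor in (\ref{res}) below. Since $\log(\e/\e_j)$ is of order
$j^7$ and $\log L_j$ is of order $j^6\log j$, we can choose $\e$ so that
\begin{equation}\label{small}
\sum_jL_j^4\,\e_j^{1/2}\le\eta/100 .
\end{equation}

{\bf 2nd step: the scalar equation.}
We look for $\nu$ in the form
$$
\nu[h]=\nu_++\sum_\zeta(h_\zeta+h_\zeta^*),\qquad
h_\zeta=P_\zeta h_\zeta,\qquad \|h\|:=\sum_\zeta\|h_\zeta\|_\zeta<\infty .
$$
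On $\partial B_\zeta$ write $\nu[h]+k_\zeta\cdot\varpi=E_\zeta+h_\zeta$. By
(\ref{quad}),
$$
E_\zeta=a_\zeta(z+e_\zeta),\qquad
e_\zeta=a_\zeta'z^2+\frac{\nu[h]-h_\zeta-\nu_\pm}{a_\zeta},
$$
and these functions are holomorphic in $2B_\zeta$. We require that
\begin{equation}\label{square}
(E_\zeta+h_\zeta)^2\ \hbox{ extends holomorphically to }B_\zeta,
\end{equation}
that is, $h_\zeta^2+2P_\zeta(h_\zeta E_\zeta)=0$. If $r_\zeta$ is the coefficient
of $1/z$ in $h_\zeta$, then $P_\zeta(zh_\zeta)=zh_\zeta-r_\zeta$. So
(\ref{square}) holds if, for some numbers $r_\zeta$,
\begin{equation}\label{fix}
h_\zeta={\cal F}_\zeta(h):=\frac{r_\zeta}z-\frac1z
\Big(P_\zeta(h_\zeta e_\zeta)+\frac{h_\zeta^2}{2a_\zeta}\Big).
\end{equation}
A change $\delta h$ of $h$ changes $e_\zeta$ by at most
$4\|\delta h\|/|a_\zeta|$ in norm. Hence ${\cal F}$ is $\frac12$-Lipschitz on any
set where
\begin{equation}\label{lip}
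\sup_\zeta\|e_\zeta\|_\zeta\le\frac1{50},\qquad
\sum_\zeta\frac{\|h_\zeta\|_\zeta}{|a_\zeta|}\le\frac1{50}.
\end{equation}

{\bf 3rd step: choice of the residues.}
We construct by induction a solution $h^j$ of (\ref{fix}), involving only the
nodes of level $<j$, such that
\begin{equation}\label{ind}
|\nu[h^j]-\nu_\pm|\le\e_j\quad\hbox{on }O_j^\pm .
\end{equation}
For $j=1$ there are no nodes, and (\ref{ind}) is the assumption on $\nu_\pm$.

Given $h^j$, let $g=\nu_\pm-\nu[h^j]$ on $O_j^\pm$. This function is holomorphic,
vanishes at infinity, and satisfies $g^*=g$. With both circles oriented
counterclockwise, the Cauchy integral
$$
G(s)=\frac1{2\pi i}\Big(\oint_{\Lambda_j^+}-\oint_{\Lambda_j^-}\Big)
\frac{g(\xi)\,d\xi}{s-\xi}
$$
equals $g$ on $O_{j+1}^\pm$ and $0$ on $M_j$.

For $\xi$ on the upper half-circles choose, in a piecewise constant way, $q_j$
nodes $\zeta_l$ of level $j$ within $d_j$ of $\xi$. Lagrange interpolation in the
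variable $\xi$ gives
$$
\frac1{s-\xi}=\sum_l\frac{p_l(\xi)}{s-\zeta_l}
+\frac1{s-\xi}\prod_l\frac{\xi-\zeta_l}{s-\zeta_l},\qquad
p_l(\xi)=\prod_{l'\ne l}\frac{\xi-\zeta_{l'}}{\zeta_l-\zeta_{l'}} .
$$
Here $|p_l|\le(Cq_j)^{q_j}$. On $O_{j+1}^\pm\cup M_j$ the last term is at most
$9^{-q_j}/(10d_j)$ in modulus. We integrate the first sum over the upper
half-circles and add the conjugate expression. This defines the numbers $r_\zeta$
of level $j$ and a rational function $f_j=\sum(r_\zeta/z+(r_\zeta/z)^*)$. Setting
$\delta_j=8^{-q_j}\e_j$, we have for large $q_0$
\begin{equation}\label{res}
\sum_{{\rm level}\ j}|r_\zeta|\le(Cq_j)^{q_j+2}\e_j\le L_j\e_j,\qquad
|f_j-G|\le\delta_j\ \hbox{ on }O_{j+1}^\pm\cup M_j .
\end{equation}
In particular $|f_j|\le\delta_j$ on all the doubled discs of lower level.

Let $\hat h$ be $h^j$ completed by the new components $r_\zeta/z$, so that
$\nu[\hat h]=\nu[h^j]+f_j$. We shall find $h^{j+1}$ in the ball
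$\|h-\hat h\|\le4\delta_j$. Assume that the previous steps were performed in the
corresponding balls. For $h$ in the present ball and each level $l\le j$,
(\ref{ind}) and (\ref{res}) give
\begin{equation}\label{apriori}
\begin{gathered}
\sum_{{\rm level}\ l}\|h_\zeta\|_\zeta\le L_l\e_l+4\sum_{l'\ge l}\delta_{l'}
\le2L_l\e_l,\\
\sup_{2B_\zeta}|\nu[h]-h_\zeta-\nu_\pm|\le\e_l+2L_l\e_l+9\sum_{l'\ge l}\delta_{l'}
\le4L_l\e_l\qquad(\zeta\hbox{ of level }l).
\end{gathered}
\end{equation}
By (\ref{small}), the bounds (\ref{lip}) hold in the ball.

We now estimate ${\cal F}(\hat h)-\hat h$. For an old node, $e_\zeta$ has changed
by $f_j/a_\zeta$. So the old nodes contribute at most
$2\delta_j\sum\|h^j_\zeta\|_\zeta/|a_\zeta|\le\delta_j$. For a new node,
$P_\zeta(\hat h_\zeta e_\zeta)=r_\zeta e_\zeta(\zeta)/z$, and
$|e_\zeta(\zeta)|\le3L_j^2\e_j$. So the new nodes contribute at most
$4L_j^3\e_j^2\le\delta_j$.

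The contraction mapping theorem gives a solution $h^{j+1}$ in the ball. On
$O_{j+1}^\pm$ we get $|\nu[h^{j+1}]-\nu_\pm|\le9\delta_j\le\e_{j+1}$, which closes
the induction.

The $h^j$ converge in norm to a solution $h$ of (\ref{fix}), for which
(\ref{lip}) and (\ref{apriori}) hold. The function $\nu=\nu[h]$ satisfies $(ii)$.

{\bf 4th step: the matrices.}
Fix $\zeta$ of level $l$, drop the index $\zeta$, and let $\Delta=E+h$. Put
$\beta=(2L_l\e_l/|a|)^{1/2}$ and $b=|a|\beta$. By (\ref{square}), the matrix
$$
M=\begin{pmatrix}E&b\\(\Delta^2-E^2)/b&-E\end{pmatrix}
$$
is holomorphic in $B_\zeta$. On the boundary $MT=\Delta\,T\sigma_3$, where
$$
T=\begin{pmatrix}1&-b/(2E+h)\\h/b&1\end{pmatrix}.
$$
By (\ref{lip}) and (\ref{apriori}), both off-diagonal entries of $T$ have norm at
most $\beta$. Let $Z=\exp(\frac i2(k\cdot\theta)\sigma_3)$ and
$T_\zeta=Z^{-1}TZ$, which is $2\pi$-periodic in $\theta$. Since
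$Z\bullet(\frac i2\nu\sigma_3)=\frac i2\Delta\sigma_3$, we find
$$
T_\zeta\bullet(\tfrac i2\nu\sigma_3)
=\tfrac i2\big(Z^{-1}MZ-(k\cdot\varpi)\sigma_3\big),
$$
which is holomorphic in $B_\zeta$. Moreover
$\|T_\zeta-1\|_\zeta\le2\beta e^{|k|}\le4L_l^2\e_l^{1/2}$. Define
$T_{\bar\zeta}=T_\zeta^\dagger$. Then $(iii)$ follows from (\ref{small}).
\end{proof}

\subsection{The family of vector fields}

The zeros of the functions $l\cdot\varpi(s)$, with $l=(l_1,l_2,0)\in\Z^3$ and
$l_2\ne0$, are dense in $\R$. Choose such vectors $l^j$, $j\ge1$, with $|l^j|$
strictly increasing, and numbers $0<R_j<1$ with
$$
R_{j+1}<R_j/4,\qquad l^j\cdot\varpi(R_j)=0 .
$$
Choose $0<w_j<R_j/4$ so small that
\begin{equation}\label{zone}
|l^j\cdot\varpi(s)|\le R_je^{-|l^j|}\qquad
\hbox{for }s\in\Sigma_j:=[R_j-w_j,R_j+w_j].
\end{equation}

\begin{lemma}\label{lem:field}
There is a vector field
$X_s=\varpi(s)\cdot\partial_\theta+a(\theta,\alpha,s)\partial_\alpha$ on $\T^4$,
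real analytic in $(\theta,\alpha,s)$, such that:
\begin{itemize}
\item[$(i)$] $X_0$ is the constant field $(\om_1,\om_2,\om_3,\om_4)$;
\item[$(ii)$] for each real $s$, $X_s$ is the image of a constant field
$\Om(s)=(\varpi(s),\nu(s))$ under a diffeomorphism $\Theta_s$ which preserves
$\theta$, depends continuously on $s$, and is holomorphic and $1/100$-close to the
identity for $|\im\vphi_j|<4/5$;
\item[$(iii)$] $\nu(s)\in\om_1{\bf Q}$ for all $s>0$ outside $\bigcup_j\Sigma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\eta_0>0$. Let $\e^{(j)}$ be given by lemma \ref{lem:wall} for
$(R_j,w_j,2^{-j}\eta_0)$. Choose $\nu_j\in\om_1{\bf Q}$ tending to $\om_4$, with
$|\nu_j-\om_4|\le1$ and $|\nu_j-\nu_{j+1}|\le\e^{(j)}$. Apply lemma \ref{lem:wall}
in the $j$-th annulus with $\nu_+=\nu_j$ and $\nu_-=\nu_{j+1}$.

The annuli are disjoint. The resulting functions fit together into one function
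$\nu$ on the complement ${\cal X}\supset\R$ of all the discs. It is constant
between consecutive annuli and, with $\nu(0)=\om_4$, continuous. We have
$\sum\|T_\zeta-1\|_\zeta\le\eta_0$, where $\zeta$ now runs over all the centres,
in both half-planes.

We look for $\Psi=1+\sum_\zeta\Psi_\zeta$, with $\Psi_\zeta=P_\zeta\Psi_\zeta$,
such that each $\Psi T_\zeta^{-1}$ extends holomorphically to $B_\zeta$. This is
the linear system
$$
\Psi_\zeta=P_\zeta\big(\Psi(1-T_\zeta^{-1})\big).
$$
Since $\|\Psi\|_\zeta\le1+2\sum_{\zeta'}\|\Psi_{\zeta'}\|_{\zeta'}$, it is a
contraction for the norm $\sum\|\Psi_\zeta\|_\zeta$. Its solution is continuous on
${\cal X}$, holomorphic in the interior, and $\Psi=1+O(\eta_0)$. By uniqueness
$\Psi^\dagger=\Psi$. By the maximum principle the extension of $\Psi T_\zeta^{-1}$
is also $1+O(\eta_0)$, hence invertible.

Define $A=\Psi\bullet(\frac i2\nu\sigma_3)$ on ${\cal X}$. On $\partial B_\zeta$,
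$$
A=(\Psi T_\zeta^{-1})\bullet\big(T_\zeta\bullet(\tfrac i2\nu\sigma_3)\big).
$$
So $A$ extends holomorphically across $\partial B_\zeta$ to $B_\zeta$. The discs
accumulate only at $0$ and on a sequence of circles shrinking to $0$. The matrix
$A$ is continuous on ${\cal X}$, and the maximum principle in the discs shows that
its extension is continuous at these accumulation points. A continuous function
which is holomorphic off a circle is holomorphic, by Morera's theorem, and $0$ is
a removable singularity. Therefore $A$ is {\it entire} in $s$.

Replace $\Psi$ by $\Psi(\theta,0)^{-1}\Psi(\theta,s)$, and $A$ accordingly. Then
$A$ is still holomorphic, $A^\dagger=A$, and $A(\theta,0)=\frac i2\om_4\sigma_3$.
For real $(\theta,s)$ the system $\dot v=Av$ preserves the circle $|v_1/v_2|=1$.
The angle defined by $e^{i\alpha}=v_1/v_2$ satisfies
$$
\dot\alpha=a(\theta,\alpha,s):=2\im(A_{11}+A_{12}e^{-i\alpha}).
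$$
This defines $X_s$. The M\"obius transformation of $e^{i\alpha}$ with matrix
$\Psi(\theta,s)$ defines $\Theta_s$. Properties $(i)$--$(iii)$ follow if $\eta_0$
is small.
\end{proof}

\subsection{The diffusion orbits}

For real $\mu$, let $\widehat V_k(\mu)$, $k\in\Z^4$, denote the Fourier
coefficients of $V\circ\Theta_\mu$.

\begin{lemma}\label{lem:pot}
There is a real analytic $V:\T^4\to\R$ such that:
\begin{itemize}
\item[$(i)$] for almost every $\mu>0$, $\widehat V_k(\mu)\ne0$ for all $k\ne0$;
\item[$(ii)$] $|\widehat V_{(l^j,0)}(\mu)|\ge\frac14e^{-|l^j|/2}$ for all large
$j$ and all $\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $V=V_1+V_2$, where
$$
V_1=\sum_je^{-|l^j|/2}\cos(l^j\cdot\theta),\qquad
V_2=\sum_{k\in\Z^4}e^{-2|k|}\big(b_k\cos(k\cdot\vphi)+b_k'\sin(k\cdot\vphi)\big),
$$
and $b_k,b_k'$ are independent and uniformly distributed in $[-1,1]$. We have
$V_1\circ\Theta_\mu=V_1$. The Fourier coefficients of $V_2\circ\Theta_\mu$ are
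$O(e^{-3|k|/4})$, uniformly. This gives $(ii)$.

For fixed $k$ and $\mu$, $\widehat V_k(\mu)$ is an affine function of the random
coefficients. It is not constant, because trigonometric polynomials are dense. So
it is almost surely non-zero. By Fubini's theorem, $(i)$ holds for almost every
choice of the coefficients.
\end{proof}

\begin{theorem}\label{thm:diff}
Let $n\ge4$ and $\om\in\R^n\setminus\{0\}$. There are a real analytic system
(\ref{Hmu}), with $f$ affine in $I$, and a function ${\cal M}(\mu)\in(0,+\infty]$
tending to $+\infty$ as $\mu\to0^+$, with the following property. For almost every
small $\mu>0$, almost every $\vphi(0)\in\T^n$ and every $I(0)\in\R^n$,
$$
\sup_{t\ge0}|I(t)|\ge{\cal M}(\mu).
$$
\end{theorem}

\begin{proof}
Define
$$
{\cal H}_\mu=X_\mu(\vphi)\cdot(I_1,\dots,I_4)+\sum_{j>4}\om_jI_j+\mu V(\vphi).
$$
By lemma \ref{lem:field}-$(i)$ it has the form (\ref{Hmu}). The last $n-4$ degrees
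of freedom decouple, so we may take $n=4$. Let $(\psi,J)$ be the coordinates given
by the cotangent lift of $\Theta_\mu$. Then $|J|\le C|I|$, uniformly in $\mu$, and
with $\Om=\Om(\mu)$,
$$
\psi(t)=\psi_0+\Om t,\qquad \dot J=-\mu\nabla(V\circ\Theta_\mu)(\psi(t)).
$$
Suppose that $|J(t)|\le B$ for all $t\ge0$. Multiply $\dot J$ by
$e^{-i(k\cdot\Om)t}$, average over $[0,T]$, integrate by parts, and let
$T\to\infty$. We obtain, for every $k$,
\begin{equation}\label{bohr}
\mu\,\Big|\sum_{k':\ k'\cdot\Om=k\cdot\Om}
k'\,\widehat V_{k'}(\mu)\,e^{ik'\cdot\psi_0}\Big|\le B\,|k\cdot\Om| .
\end{equation}
Let $\mu$ satisfy lemma \ref{lem:pot}-$(i)$.

If $k\cdot\Om=0$ for some $k\ne0$, the sum in (\ref{bohr}) is an analytic function
of $\psi_0$ which is not identically zero, and it vanishes at $\psi_0$. Hence for
almost every $\psi_0$ the orbit is unbounded.

If $\Om$ is non-resonant, then $\mu\in\Sigma_j$ for some $j$, by lemma
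\ref{lem:field}-$(iii)$. Take $k=(l^j,0)$. The sum has a single term, and
(\ref{zone}) and lemma \ref{lem:pot}-$(ii)$ give $B\ge c\,e^{|l^j|/2}$ for large
$j$.

So we may take ${\cal M}=c'e^{|l^j|/2}$ on $\Sigma_j$, and ${\cal M}=+\infty$
elsewhere.
\end{proof}

We finally remove the parameter by identifying it with the square of the energy.

\begin{theorem}\label{thm:four}
Let $n\ge4$ and $\om\in\R^n\setminus\{0\}$. There are $r_0>0$ and a real analytic
Hamiltonian $H=\om\cdot I+O(|I|^2)$ on $U=\T^n\times\{|I|<r_0\}$ such that the
forward orbit of almost every point leaves $U$. In particular, the union of all
invariant tori contained in $U$ has measure zero.
\end{theorem}

\begin{proof}
Let ${\cal K}(\vphi,I,E)={\cal H}_{E^2}(\vphi,I)=\om\cdot I+O(E^2)$, where
${\cal H}_\mu$ is given by theorem \ref{thm:diff}. For small $r_0$ the equation
$E={\cal K}(\vphi,I,E)$ has a unique small solution $E=H(\vphi,I)$ on $U$. It is
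real analytic, $H=\om\cdot I+O(|I|^2)$, and we may assume that
$|\partial_E{\cal K}|\le1/2$ at $E=H$.

On the level set $\{H=E\}$ we have
$\nabla H=(1-\partial_E{\cal K})^{-1}\nabla{\cal H}_{E^2}$. So on this set the
orbits of $H$ are those of ${\cal H}_{E^2}$, up to a change of time with bounded
distortion. Reduce $r_0$ so that theorem \ref{thm:diff} applies to $\mu=E^2$, with
${\cal M}(E^2)>r_0$, for almost every value $E$ taken by $H$ on $U$. For these
$E$, the points of $\{H=E\}$ whose forward orbit stays in $U$ have their angles in
a null set.

Since $\om_1\ne0$, the functions $(\vphi,H,I_2,\dots,I_n)$ are coordinates on $U$.
The points whose forward orbit stays in $U$ form a Borel set, and by Fubini's
theorem this set has measure zero.
\end{proof}

\begin{remark}
For $\mu\in\Sigma_j$ the system ${\cal H}_\mu$ may have invariant tori in
$\T^n\times\R^n$, along which the actions make very large excursions. These are
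not contained in $U$. They play no role in Herman's conjecture, which concerns the
germ of $H$ along ${\cal T}_0$.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of lemma \ref{lem:kam}]
We use the usual Newton scheme with counterterms. It requires only lower bounds on
the moduli of the divisors, and so applies to complex $\om'$.

For $j\ge0$ let $K_j=2^jK_0$, $\sigma_0=\sigma$, and
$\sigma_{j+1}=\sigma_j-\sigma/(4(j+1)^2)>\sigma/2$. Let $U_j$ be the neighbourhood
of $D_{K_j}$ of radius $d_j=\gamma e^{-\sqrt{K_j}}/(2K_j)$, in the maximum norm. On
$U_j$ we have $|k\cdot\om'|\ge\frac12\gamma e^{-\sqrt{|k|}}$ for $0<|k|\le K_j$.

For a function $F$, let $[F]$ be the mean of $\partial_IF(\cdot,0)$. Let $\Pi F$ be
the Taylor polynomial of $F$ of degree one in $I$, minus the mean of $F(\cdot,0)$.
Set $\{F,\chi\}=\partial_IF\cdot\partial_\vphi\chi-\partial_\vphi F\cdot\partial_I\chi$.

We construct $\lambda_j$ and symplectic maps $\Phi_j$, starting from
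$\lambda_0=[P]$ and $\Phi_0={\rm id}$. Write
$$
((\om'-\lambda_j)\cdot I+P)\circ\Phi_j=\om'\cdot I+F_j,\qquad Q_j=I\circ\Phi_j,
$$
and let $e_j$ be the supremum of $|\Pi F_j|$ on $V_{\sigma_j}$. As part of the
induction, $F_j$ and $\Phi_j-{\rm id}$ are $O(\|P\|)$ on $V_{\sigma_j}$.

For $g$ affine in $I$, let $Gg$ be the solution with zero mean in $\vphi$ of
$$
\om'\cdot\partial_\vphi(Gg)=\sum_{0<|k|\le K_j}g_k(I)e^{ik\cdot\vphi}.
$$
With a loss $\varsigma$ in the width of the strip, $G$ has norm at most
$e^{C/\varsigma}$, where $C$ does not depend on $K_0$. Let
$N\chi=\Pi\{F_j-\Pi F_j,\chi\}$ for $\chi$ affine in $I$. The result is linear in
$I$ and depends only on $\chi(\cdot,0)$, so $(NG)^2=0$. Put
$$
g=(1-NG)(\Pi F_j-\delta\lambda\cdot\Pi Q_j),\qquad \chi=-Gg .
$$
Then $g=\Pi F_j-\delta\lambda\cdot\Pi Q_j+N\chi$.

We choose $\delta\lambda$ so that $[g]=0$. The matrix of this linear equation is
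$[(1-NG)\Pi Q_j]$. We have $GI=0$, and the matrix can be estimated on
$V_{\sigma/2}$ with a fixed loss. So it equals ${\rm Id}+O(\|P\|)$, uniformly in
$j$, and $|\delta\lambda|\le Ce_j$.

Let $\lambda_{j+1}=\lambda_j+\delta\lambda$ and $\Phi_{j+1}=\Phi_j\circ\phi$, where
$\phi$ is the time-one map of the derivation $\{\cdot,\chi\}$. The terms of first
order in $\Pi F_{j+1}$ are $g+\om'\cdot\partial_\vphi\chi$. They consist of the
Fourier modes of $g$ with $|k|>K_j$. By Cauchy's estimates, the increments of
$F_j$ and $\Phi_j$ on $V_{\sigma_{j+1}}$ are at most $e^{C(j+1)^2}e_j$, and
$$
e_{j+1}\le e^{C(j+1)^2}\,e_j\Big(e_j+\exp\big(-K_j/(C(j+1)^2)\big)\Big).
$$
If $K_0$ is large and $\delta$ small, induction gives
$e_j\le C\|P\|\exp(-(7/4)^j)$, and the increments are summable. The $j$-th
increments are holomorphic in $(P,\om')$ for $\om'\in U_j$, and real for real data.
They all vanish in case $(ii)$. For $\om'\in D$ the limit satisfies $(i)$.

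Choose smooth cut-off functions $\beta_j(\om')$, invariant under conjugation, equal
to $1$ within $d_j/4$ of $D_{K_j}$, vanishing at distance $\ge d_j/2$, and with
derivatives of order $l$ bounded by $C_ld_j^{-l}$. Define
$$
\lambda=\lambda_0+\sum_j\beta_j(\lambda_{j+1}-\lambda_j),\qquad
\Phi={\rm id}+\sum_j\beta_j(\Phi_{j+1}-\Phi_j).
$$
Let $\lambda^K$ be the partial sum over $K_j\le K$. Since $(7/4)^j\ge cK_j^{4/5}$
and $\log(1/d_j)=O(\sqrt{K_j})$, both series converge with all their derivatives,
and $(iii)$ holds.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:sub}]
The determinant of $(\om+\Om,\Om',\Om'')$ is a non-zero constant times $W$. Let
$g=k\cdot(\om+\Om)/|k|$, whose $C^3$ norm is bounded independently of $k$. Where
$|W|\ge\kappa$ we have $\max(|g|,|g'|,|g''|)\ge c\kappa$.

Divide $[0,r_0]$ into $O(1/\kappa)$ intervals of length at most $c'\kappa$, with
$c'$ small. On each interval which meets $\{|W|\ge\kappa\}$, one of
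$|g|,|g'|,|g''|$ is at least $c\kappa/2$ throughout. In each of the three cases,
the part of the interval where $|g|\le b$ has measure at most $C(b/\kappa)^{1/2}$.
Summing over the intervals proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V.I. Arnold, {\it Instability of dynamical systems with several
degrees of freedom}, Soviet Math. Dokl. 5 (1964).

\bibitem{BB} M. Berti, P. Bolle, {\it Arnold's diffusion in nearly integrable
isochronous Hamiltonian systems}, arXiv preprint, November 2000.

\bibitem{BF} A. Bounemoura, G. Farr\'e, {\it Positive measure of effective
quasi-periodic motion near a Diophantine torus}, arXiv:2105.01297.

\bibitem{CMS} C. Carminati, S. Marmi, D. Sauzin, {\it There is only one KAM
curve}, arXiv:1104.2979.

\bibitem{EFK} L.H. Eliasson, B. Fayad, R. Krikorian, {\it Around the stability of
KAM tori}, Duke Math. J. 164 (2015); arXiv:1311.7334.

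\bibitem{FF} G. Farr\'e, B. Fayad, {\it Instabilities for analytic quasi-periodic
invariant tori}, arXiv:1912.01575.

\bibitem{FK} B. Fayad, R. Krikorian, {\it Some questions around quasi-periodic
dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem{Ga} M. Garay, {\it The Herman conjecture}, arXiv:1206.1245.

\bibitem{He} M. Herman, {\it Some open problems in dynamical systems}, Proc. ICM
1998, Doc. Math., Vol. II, 797--808.

\bibitem{HGDR} J. Hietarinta, B. Grammaticos, B. Dorizzi, A. Ramani,
{\it Coupling-constant metamorphosis and duality between integrable Hamiltonian
systems}, Phys. Rev. Lett. 53 (1984).

\bibitem{MS} S. Marmi, D. Sauzin, {\it A quasianalyticity property for monogenic
solutions of small divisor problems}, arXiv:0706.0138.

\bibitem{Mo} J. Moser, {\it Convergent series expansions for quasi-periodic
motions}, Math. Ann. 169 (1967).

\bibitem{Py} A.S. Pyartli, {\it Diophantine approximations on submanifolds of
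Euclidean space}, Funct. Anal. Appl. 3 (1969).

\bibitem{Ra} T. Ransford, {\it Potential theory in the complex plane}, Cambridge
University Press, 1995.

\bibitem{Ru} H. R\"ussmann, {\it \"Uber die Normalform analytischer Hamiltonscher
Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann.
169 (1967).

\bibitem{Wo} J. Wolff, {\it Sur les s\'eries $\sum A_k/(z-\alpha_k)$}, C. R. Acad.
Sci. Paris 173 (1921).

\bibitem{ZS} V.E. Zakharov, A.B. Shabat, {\it Integration of nonlinear equations
of mathematical physics by the method of inverse scattering II}, Funct. Anal.
Appl. 13 (1979).

\end{thebibliography}

\end{document}
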